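\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\newcommand\res{\mathop{\hbox{\vrule height 7pt width .5pt depth 0pt
\vrule height .5pt width 6pt depth 0pt}}\nolimits}
\newcommand\eps{\varepsilon}
\newcommand\loc{\mathrm{loc}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Div}{div}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\calL{\mathcal{L}}
\newcommand\calH{\mathcal{H}}
\newcommand\calE{\mathcal{E}}
\newcommand\sfE{\mathsf{E}}
\newcommand\sfm{\mathsf{m}}
\newcommand\dd{\,{\mathrm d}}
\newcommand\dx{\dd x}
\newcommand\dy{\dd y}
\newcommand\dH{\dd{\mathcal H}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
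\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large Superlinear free-discontinuity models:\\[1.5mm]
fractal minimizers and the sharp dimension of the crack}\\[5mm]
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}[c]{0.8\textwidth}
We determine how large the crack of a minimizer can be for free-discontinuity
energies whose surface density behaves like $|[u]|^\gamma$, $0<\gamma<1$, at small
openings. For quadratic bulk densities the closure of the jump set has dimension at
most $n-1+\frac{\gamma}{2-\gamma}$, and this bound is optimal for every $n\ge2$ and
every $\gamma$. In particular, the theorem of De Giorgi, Carriero and Leaci fails in
this class: there are autonomous energies and polynomial boundary data for which
every minimizer has, in the interior of the domain, a jump set of infinite measure
with a fractal closure.
\end{minipage}
\end{center}

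\tableofcontents

\section{Introduction}
In variational models of fracture, a deformation $u:\Omega\subset\R^n\to\R^m$ and its
crack are found together by minimizing an energy of the form
\begin{equation}\label{e:F}
F(u;A):=\int_A\Psi(\nabla u)\dx+\int_{J_u\cap A}g([u],\nu_u)\dH^{n-1}.
\end{equation}
Here $J_u$ is the jump set of $u$, $\nu_u$ its normal, and $[u]$ the opening. Minimizers
are obtained in the space $SBV$ or in one of its variants \cite{Ambrosio1990,AFP}, where
$J_u$ is only a countably rectifiable set and may well be dense. The first task of the
regularity theory is to decide whether such a weak minimizer describes a crack in the
classical sense, that is, a closed set of finite area outside which $u$ is regular.

If $g$ is bounded away from zero, as in brittle fracture, the area of $J_u$ is
controlled by the energy. For the Mumford--Shah functional, De Giorgi, Carriero and Leaci
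\cite{DCL} proved in addition that $\calH^{n-1}(\Omega\cap\overline{J_u}\setminus J_u)=0$.
Their theorem has been extended to vector-valued problems \cite{FonsecaFusco} and to
linear elasticity \cite{CFI19,CCI,FLS}. For the Mumford--Shah functional one also knows
that $\nabla u\in L^p_\loc$ for some $p>2$ \cite{DePhilippisFigalli}, and the recent
preprints \cite{Deangelis,OpenAI} show that planar cracks are locally finite unions of arcs.

Much less is known for cohesive energies, in which $g$ vanishes with the opening. For
densities with a finite slope at the origin, Dal Maso and Garroni \cite{DalMasoGarroni}
bounded the gradient of smooth local minimizers, and Caffarelli, Cagnetti and Figalli
\cite{CCF} proved optimal regularity when the crack lies in a prescribed hyperplane. We
are concerned with the superlinear case and with a free crack. We assume that
$g:\R^m\times S^{n-1}\to[0,\infty)$ is a Borel function with
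\begin{equation}\label{e:g}
g(z,\nu)=g(-z,-\nu),\qquad \frac1c\, g_0(|z|)\le g(z,\nu)\le c\,g_0(|z|),
\end{equation}
where $g_0$ is continuous, nondecreasing, subadditive, and for some $\gamma\in(0,1)$
\begin{equation}\label{e:g0}
\lim_{s\to0}\frac{g_0(s)}{s^\gamma}\in(0,\infty).
\end{equation}
Conti, Focardi and Iurlano \cite{CFI23,CFI25} have developed the Direct Method for these
energies. In particular, by \cite[Proposition~1.1]{CFI25}, if in addition
\begin{equation}\label{e:gell}
g\text{ is $BV$-elliptic}\quad\text{and}\quad|g(z,\nu)-g(z',\nu)|\le c\,g_0(|z-z'|),
\end{equation}
then the surface term is lower semicontinuous along sequences which converge in measure
and have equiintegrable approximate gradients. The main difficulty in those works is that
functions of finite energy may have $\calH^{n-1}(J_u)=\infty$. This leaves open whether
\emph{minimizers} ever do, or whether minimality restores the classical picture.

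We show that it does not, and for quadratic $\Psi$ we find the exact extent of the
failure. We begin with what survives. Let $\Psi$ be convex, positively $q$-homogeneous for
some $q>1$, and positive away from the origin. Assume that every
$v\in W^{1,q}(B_r;\R^m)$ which minimizes $\int_{B_r}\Psi(\nabla v)\dx$ for its own boundary values
obeys
\begin{equation}\label{e:Lip}
\|\nabla v\|^q_{L^\infty(B_{r/2})}\le \frac c{r^n}\int_{B_r}|\nabla v|^q\dx.
\end{equation}
This holds for all positive definite quadratic forms, and for $\Psi(\xi)=|\xi|^q$
\cite{Uhlenbeck,AcerbiFusco}.

\begin{theorem}\label{t:upper}
Let $n\ge2$, let $\Psi$ be as above, let $g$ satisfy \eqref{e:g}--\eqref{e:g0}, and set
\[
D:=n-1+\gamma\,\frac{q-1}{q-\gamma}<n.
\]
There is $\eps_0>0$ such that the following holds for every local minimizer $u$ of $F$ in
$\Omega$, with $K:=\Omega\cap\overline{J_u}$. The function $u$ is locally Lipschitz in
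$\Omega\setminus K$, and
\begin{equation}\label{e:density}
F(u;B_r(x))\ge\eps_0r^D\qquad\text{if }x\in K,\ r\le1,\ B_r(x)\subset\subset\Omega.
\end{equation}
Consequently $\calH^D(K)=0$, and compact subsets of $K$ have upper Minkowski dimension at
most $D$.
\end{theorem}

The proof follows the scheme of \cite{DCL}, and the exponent $D$ is the one dictated by
scaling. One might expect it to be far from the truth, since the energies are autonomous
and have no source terms. Our main result is that, for $q=2$, it cannot be lowered at all.

\begin{theorem}\label{t:fractal}
Let $n=m=2$, $\gamma\in(0,1)$, $1<d<1+\frac\gamma{2-\gamma}$, $p>2$, and
$\bar w(x):=(x_1x_2,0)$. There are a positive definite quadratic form $\Psi$, a continuous
density $g$ satisfying \eqref{e:g}--\eqref{e:gell} with $g_0(s)=s^\gamma+s$, an open
ellipse $\Omega$, and $\eps_1>0$ with the following property. If
$w\in W^{1,2}_\loc(\R^2;\R^2)$ and $\|\nabla w-\nabla\bar w\|_{L^2(\Omega)}\le\eps_1$, then
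\begin{equation}\label{e:Dirichlet}
\min\big\{F(u;\overline\Omega):\ u\in SBV_\loc(\R^2;\R^2),\ u=w\text{ in }\R^2\setminus\Omega\big\}
\end{equation}
has a solution, and for every solution $u$ there is a compact set
$\Sigma\subset\Omega\cap\overline{J_u}$ such that
\begin{itemize}
\item[(i)] $\dim_\calH\Sigma\ge d$;
\item[(ii)] $\calH^1(J_u\cap U)=\infty$ for every open set $U\supset\Sigma$;
\item[(iii)] $\nabla u\notin L^p(U;\R^{2\times2})$ for every open set $U\supset\Sigma$.
\end{itemize}
\end{theorem}

Since $J_u$ has dimension one, (i) gives $\dim_\calH(\Omega\cap\overline{J_u}\setminus J_u)\ge d>1$.
Thus problem \eqref{e:Dirichlet} has no classical solution, and none in
$SBV^2$, for a whole open set of boundary data. Jump sets of infinite measure, as allowed
in \cite{CFI23,CFI25}, are therefore indispensable for existence. Together, the two
theorems give the following.

\begin{corollary}\label{c:sharp}
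Let $n\ge2$, $m=2$ and $\gamma\in(0,1)$. The supremum of
$\dim_\calH(\Omega\cap\overline{J_u})$ over all positive definite quadratic forms $\Psi$, all
$g$ satisfying \eqref{e:g}--\eqref{e:gell}, and all local minimizers $u$ of $F$, equals
$n-1+\frac\gamma{2-\gamma}$.
\end{corollary}

We describe the mechanism behind Theorem~\ref{t:fractal}. For a large integer $\kappa$ and
a small $\delta>0$ we take
\begin{equation}\label{e:Psi}
\Psi(\nabla u)=\kappa(\partial_1u_1)^2+\frac{(\partial_2u_1)^2}\kappa
+\frac{(\partial_1u_2)^2}\kappa+\kappa(\partial_2u_2)^2-2\delta\,\nabla u_1\cdot\nabla u_2 .
\end{equation}
The surface density favours openings in the lattices $h_k\Z$, where $h_k=\lambda^k$, with $k$
even for $u_1$ and odd for $u_2$. The end of a crack with such an opening is a dislocation.
Minimality bounds the stress, and this forces $\partial_1u_2$ to be close to
$\delta\kappa\,\partial_1u_1$ on average. Hence a dislocation of $u_1$ with Burgers vector $h_k$
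is accompanied by a horizontal row of dislocations of $u_2$ with total Burgers vector of order
$\delta\kappa h_k$. By symmetry, each of these is accompanied by a vertical row of smaller
dislocations of $u_1$, and so on. With $\lambda$ slightly smaller than $1/\kappa$, each dislocation
produces $\kappa^2$ new ones, while lengths shrink by the factor $\lambda^{2-\gamma}$. This gives a
dimension close to $2/(2-\gamma)$.

We never need to identify the minimizer. The argument rests on an energy bound which holds at all
points and scales with only logarithmic losses in $\kappa$ (Proposition~\ref{p:energy}). Several
tools are borrowed. The rounding in Lemma~\ref{l:cacc} is that of
\cite[Theorem~3.3]{Ambrosio1990} and \cite[Proposition~2.1]{CFI25}. Bounding the stress by opening
a small test crack is in the spirit of \cite{DalMasoGarroni}. Circle-valued $SBV$ maps were used to
describe dislocations in \cite{DLSVG}. Lemma~\ref{l:jac} is a variant of the Jacobian estimate of
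Jerrard and Soner \cite{JerrardSoner}, and the merging of rectangles in Section~\ref{ss:mult} comes
from the ball construction \cite{Jerrard,Sandier}.

Our examples are vector-valued and anisotropic, and $g$ is not monotone in the opening. We do not
know whether jump sets of minimizers have locally finite measure in the scalar model
$\Psi(\xi)=|\xi|^2$, $g(z,\nu)=|z|^\gamma$, nor whether $D$ is optimal for $q\ne2$.

Section~\ref{s:upper} contains the proof of Theorem~\ref{t:upper}. Section~\ref{s:fractal},
which is independent of it, contains the construction and the proofs of
Theorem~\ref{t:fractal} and Corollary~\ref{c:sharp}.

\subsection{Notation}
For $BV$ functions and for the definition of $BV$-ellipticity we follow \cite{AFP}. We write
$\nabla u$ for the approximate gradient and $D^ju$ for the jump part of $Du$, and we set $[u]=0$
outside $J_u$. A \emph{local minimizer} in the open set $\Omega$ is a function
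$u\in SBV_\loc(\Omega;\R^m)$ such that $F(u;A)<\infty$ and $F(u;A)\le F(v;A)$ whenever
$A\subset\subset\Omega$ is open, $v\in SBV_\loc(\Omega;\R^m)$ and $\{u\ne v\}\subset\subset A$.
The open $r$-neighbourhood of a set $S$ is $(S)_r$, and $\varphi_r$ is a standard mollifier
supported in $B_r$. For $a,b\in\R^2\simeq\mathbb C$ we put $a\wedge b:=a_1b_2-a_2b_1$. Rectangles are
closed and have sides parallel to the axes.

\section{Upper bound on the dimension}\label{s:upper}

The least concave majorant of a nondecreasing subadditive function is at most twice the function.
We may therefore assume that $g_0$ is concave and nondecreasing, with
\begin{equation}\label{e:g0unif}
c^{-1}s^\gamma\le g_0(s)\le c\,s^\gamma\qquad\text{for }s\in[0,1].
\end{equation}
Let $\alpha:=\frac{q-1}{q-\gamma}$, so that $D=n-1+\alpha\gamma=n+q(\alpha-1)$. If $u$ is a local
minimizer and $r\le1$, then $r^{-\alpha}u(x+r\,\cdot)$ is a local minimizer for the densities $\Psi$
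and $r^{-\alpha\gamma}g(r^\alpha z,\nu)$, and energies are multiplied by $r^{-D}$. Conditions
\eqref{e:g} and \eqref{e:g0unif} are preserved with the same constants, $g_0$ being rescaled in
the same way.

\begin{lemma}\label{l:decay}
There are $\tau,\eps_0\in(0,1)$ such that, for every local minimizer $u$ and every ball
$B_r(x)\subset\subset\Omega$ with $r\le1$ and $F(u;B_r(x))\le\eps_0r^D$,
\[
F(u;B_{\tau r}(x))\le\tau^DF(u;B_r(x)).
\]
\end{lemma}
\begin{proof}
Fix $\tau\le1/8$, to be chosen below; the constants $C$ do not depend on it. If no $\eps_0$ works,
then by scaling there are densities $g_j$, $g_{0,j}$ as above and local minimizers
$u_j\in SBV(B_1;\R^m)$ of the corresponding energies $F_j$ with
\[
\eps_j:=F_j(u_j;B_1)\to0,\qquad F_j(u_j;B_\tau)>\tau^D\eps_j.
\]
We may assume that each component of $u_j$ has median zero, and that the measures
$\eps_j^{-1}F_j(u_j;\cdot)$ converge weakly-$*$ in $B_1$ to a measure $\mu$. Then
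$\mu(\overline{B_\tau})\ge\tau^D$.

{\bf Step~1. Compactness.}
Let $\bar u_j$ be obtained by truncating each component of $u_j$ at $\pm2$, and let
$v_j:=\eps_j^{-1/q}\bar u_j$. Since $|[\bar u_j]|\le C\min\{|[u_j]|,1\}$, we have
$|D^j\bar u_j|(B_1)\le C\eps_j$. Hence $|D^jv_j|(B_1)\to0$, $\nabla v_j$ is bounded in $L^q$, and $v_j$ is
bounded in $L^1$ by Poincar\'e's inequality. Along almost every segment, the increment of $\bar u_j$
is at most $a+\min\{b,C\}$, where $a$ is the integral of $|\nabla\bar u_j|$ and $b$ is the sum of the jumps.
Its $q$-th power is thus at most $C(a^q+b)$, so that
\[
\int_{B_{1-|h|}}|v_j(x+h)-v_j(x)|^q\dx\le C(|h|^q+|h|).
\]
Along a subsequence, $v_j\to v$ in $L^q_\loc(B_1)$ and $\nabla v_j\rightharpoonup\nabla v$ in $L^q$,
with $v\in W^{1,q}(B_1;\R^m)$. Moreover, $A_j:=B_{3/4}\cap\{|u_j|>1\}$ satisfies
$\calL^n(A_j)\le C\eps_j$. In particular $\eps_j^{-1/q}\nabla u_j\rightharpoonup\nabla v$ in $L^q(B_{3/4})$.

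{\bf Step~2. Cost of the truncation.}
Let $G_j(t):=\min\{(t-1)_+,1\}\,g_{0,j}(t)$. By concavity and \eqref{e:g0unif}, the $G_j$ are
uniformly Lipschitz and $|G_j(t)-G_j(t')|\le Cg_{0,j}(|t-t'|)$. The function $\phi_j:=G_j(|u_j|)$ vanishes in
$B_{3/4}\setminus A_j$, hence
\[
|D\phi_j|(B_{3/4})\le C\eps_j^{1/q}\calL^n(A_j)^{1-1/q}+C\eps_j\le C\eps_j .
\]
Since $g_{0,j}(|u_j-\bar u_j|)\le\phi_j$, the inequalities of H\"older and Sobolev give, for large $j$,
\begin{equation}\label{e:cut}
\int_{B_{3/4}}g_{0,j}(|u_j-\bar u_j|)\dx\le C\calL^n(A_j)^{1/n}|D\phi_j|(B_{3/4})\le C\eps_j^{1+1/n}.
\end{equation}

{\bf Step~3. Conclusion.}
Let $\rho<\rho'<3/4$ with $\mu(\partial B_\rho)=0$, and let $w\in W^{1,q}(B_1;\R^m)$ agree with $v$ outside
$B_\rho$. Take $\chi\in C_c^\infty(B_{\rho'};[0,1])$ with $\chi=1$ on $B_\rho$. By \eqref{e:cut} there are radii
$\rho_j<\rho'$ with $\supp\chi\subset B_{\rho_j}$ such that $\bar u_j$ can be joined to $u_j$ across
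$\partial B_{\rho_j}$ at the cost $o(\eps_j)$. We compare $u_j$ with the function equal to
$\eps_j^{1/q}(\chi w+(1-\chi)v_j)$ in $B_{\rho_j}$ and to $u_j$ elsewhere. Its jumps in $B_{\rho_j}$ are
$(1-\chi)[\bar u_j]$. Using \eqref{e:g}, the monotonicity of $g_{0,j}$, and $v_j\to v$ in $L^q_\loc$, we get
\[
\mu(B_\rho)\le\int_{B_\rho}\Psi(\nabla w)\dx+C\mu(\overline{B_{\rho'}}\setminus B_\rho)
+C\int_{B_{\rho'}\setminus B_\rho}|\nabla v|^q\dx .
\]
The last two terms vanish as $\rho'\downarrow\rho$. On the other hand
$\int_{B_\rho}\Psi(\nabla v)\dx\le\mu(B_\rho)$ by convexity. Therefore $v$ minimizes the bulk energy in
$B_\rho$, and $\mu(B_\rho)=\int_{B_\rho}\Psi(\nabla v)\dx$. This holds for almost every $\rho<3/4$, so
\eqref{e:Lip} yields $\mu(\overline{B_\tau})\le C\tau^n$. As $D<n$, this is a contradiction for small $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Suppose that $F(u;B_r(x))<\eps_0r^D$, and choose $r'<r$ with $F(u;B_r(x))\le\eps_0(r')^D$. For
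$y\in B:=B_{r-r'}(x)$, iterating Lemma~\ref{l:decay} gives $F(u;B_s(y))\le Cs^D$ for all $s\le r'$. The
measure $g([u],\nu_u)\calH^{n-1}\res J_u$ has positive $(n-1)$-dimensional density at
$\calH^{n-1}$-almost every point of $J_u$, and $D>n-1$. Hence $\calH^{n-1}(J_u\cap B)=0$. So $u$ is a Sobolev
minimizer of the bulk energy in $B$, and is locally Lipschitz there by \eqref{e:Lip}. In particular
$x\notin K$. This proves \eqref{e:density}. The Lipschitz continuity in $\Omega\setminus K$ follows from
\eqref{e:Lip} in the same way.

By \eqref{e:density}, a compact subset of $K$ contains the centres of at most $Cr^{-D}$ disjoint balls of
small radius $r$. This gives the bound on the Minkowski dimension, and $\calL^n(K)=0$. By
\cite[Theorem~2.56]{AFP}, $\calH^D(K\setminus J_u)\le CF(u;K\setminus J_u)=0$. Finally $\calH^D(J_u)=0$,
since $J_u$ is countably rectifiable.
\end{proof}

\section{Fractal minimizers}\label{s:fractal}

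In this section $n=m=2$ and $\gamma\in(0,1)$ is fixed. The constants $C,c>0$ depend only on $\gamma$.
The parameter $\delta\in(0,1/2)$ is chosen small, depending only on $\gamma$, in Lemma~\ref{l:seed} and
Proposition~\ref{p:energy}; up to that point the constants do not depend on $\delta$. All statements hold for
sufficiently large integers $\kappa$, uniformly in the index $k$.

\subsection{Model}\label{ss:model}
We set
\[
\Lambda:=\lceil\log\kappa\rceil,\quad T:=\Lambda^5,\quad L:=T^{11},\quad
\lambda:=\frac1{\kappa L},\quad M:=\lambda^{\gamma-2},\quad R:=\frac M\kappa .
\]
Then $R=\kappa^{1-\gamma}L^{2-\gamma}$, so that $\log R\le C\Lambda$, and $R$ exceeds every fixed power of
$\Lambda$ when $\kappa$ is large. For $k\ge0$ we define
\[
h_k:=\lambda^k,\qquad t_k:=M^{-k},\qquad r_k:=Rt_k,\qquad
\sigma_k:=\frac{h_k}{r_k},\qquad s_k:=\frac{h_k}{\sigma_{k+2}} .
\]
One should think of $h_k$ as the Burgers vector of the dislocations of generation $k$, of $\sigma_k$ as the stress
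needed to create them, of $r_k$ as their spacing, and of $s_k$ as the size of their cores. They are observed at
the intermediate scale $t_k$. We shall use that
\begin{equation}\label{e:scales}
r_{k+1}=\frac{t_k}\kappa,\qquad s_k=\frac{L^2}R\,t_k,\qquad
\sigma_{k+1}=\frac RL\,\sigma_k,\qquad \sigma_kh_k^{1-\gamma}=\frac1R .
\end{equation}
Let $i(k):=1$ for even $k$ and $i(k):=2$ for odd $k$. Let $\Gamma_{-1}=\Gamma_0:=\{0\}$ and
$\Gamma_k:=h_k\Z$ for $k\ge1$. These groups are nested, since $1/\lambda$ is an integer. With
$A_1:=\diag(\kappa^{1/2},\kappa^{-1/2})$ and $A_2:=A_1^{-1}$ we define
\begin{equation}\label{e:defg}
\theta_i(z):=\sum_{k\ge1:\ i(k)=i}\sigma_k\dist(z,\Gamma_{k-2}),\qquad
g(z,\nu):=\sum_{i=1}^2\theta_i(z_i)\,|A_i\nu| .
\end{equation}
The bulk density is \eqref{e:Psi}. In terms of $\eta_i=(\eta_{i,1},\eta_{i,2}):=A_i\nabla u_i$ it reads
\[
\Psi(\nabla u)=|\eta_1|^2+|\eta_2|^2-2\delta\,\eta_1\cdot\eta_2 ,
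\]
so it is positive definite.

We call $y=A_i^{-1}x$ the \emph{$i$-coordinates}. These changes of variables preserve area. In $i$-coordinates
the gradient of $u_i$ is $\eta_i$, and the surface energy of $u_i$ is $\int_{J_{u_i}}\theta_i([u_i])\dH^1$.
Discs in these coordinates are denoted by $B^i_\rho(x):=x+A_iB_\rho$. We have
\begin{equation}\label{e:incl}
B^1_\rho(x)\subset B^2_{\kappa\rho}(x),\qquad B^2_\rho(x)\subset B^1_{\kappa\rho}(x).
\end{equation}
The domain is $\Omega:=B^1_1(0)$.

\begin{lemma}\label{l:theta}
Let $k\ge1$ and $\theta:=\theta_{i(k)}$. Then $\theta$ is even, continuous and subadditive, and
\begin{itemize}
\item[(i)] $|\theta(z)-\theta(\tilde z)|\le2\sigma_k|z-\tilde z|$ for $z,\tilde z\in\Gamma_k$;
\item[(ii)] $\theta(z+z')\ge\theta(z)+\frac12\sigma_{k+2}|z'|$ for $z\in\Gamma_k$ and $|z'|\le h_k/2$;
\item[(iii)] $\theta(z)\le C\,s_k^{-1}h_k^2\,(|z|/h_k)^\gamma$ for $|z|\le2h_k$.
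\end{itemize}
Moreover, $g$ satisfies \eqref{e:g}--\eqref{e:gell} with $g_0(s)=s^\gamma+s$ and a constant depending on $\kappa$.
\end{lemma}
\begin{proof}
Each term of the series is even and subadditive. By \eqref{e:scales}, $b_0:=\sigma_{l+2}h_l^{1-\gamma}$ does not
depend on $l$. For $l\ge3$ the term of index $l$ is at most $b_0h_{l-2}^\gamma$, so the series converges uniformly.
The terms of index at most $k$ add up to a $2\sigma_k$-Lipschitz function. The others vanish on $\Gamma_k$, and the
first of them equals $\sigma_{k+2}|z'|$ at $z+z'$. This proves (i) and (ii).

For (iii), let $z\ne0$ and choose $l\ge k$ with $i(l)=i(k)$ and $2h_{l+2}<|z|\le2h_l$. Then
\[
\theta(z)\le2\sigma_{l+2}|z|+2b_0h_{l+2}^\gamma\le6b_0|z|^\gamma ,
\]
and $b_0=s_k^{-1}h_k^{2-\gamma}$. Conversely, if $h_{k+2}/2<|z|\le h_k/2$, then
$\theta(z)\ge\sigma_{k+2}|z|\ge c_\kappa|z|^\gamma$ with $c_\kappa>0$ independent of $k$. Since $\theta(z)$ is the sum of a
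positive multiple of $|z|$ and of a bounded nonnegative function, \eqref{e:g} follows. The inequality in \eqref{e:gell} is then a
consequence of subadditivity.

It remains to check that $\theta_i(z_i)|A_i\nu|$ is $BV$-elliptic. Given $\nu$, let $e:=A_i^2\nu/|A_i\nu|$. Then
$|e\cdot\nu'|\le|A_i\nu'|$ for all $\nu'$, with equality for $\nu'=\nu$. Take a piecewise constant competitor in a unit
cube $Q^\nu$, and extend it by $z\chi_{\{x\cdot\nu>0\}}$. On almost every line parallel to $e$ through $Q^\nu\cap\nu^\perp$ its
jumps lie in $Q^\nu$ and add up to $z$. By slicing and subadditivity, its energy is at least
$\theta_i(z_i)|e\cdot\nu|=\theta_i(z_i)|A_i\nu|$.
\end{proof}

Problem \eqref{e:Dirichlet} has a solution. Indeed, since $g\ge c_\kappa(|z|+|z|^\gamma)$, a minimizing sequence is
bounded in $BV$ on a disc containing $\overline\Omega$, and its limit points are in $SBV$ by \cite[Theorem~4.7]{AFP}.
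The bulk term is lower semicontinuous by convexity, and the surface term by \cite[Proposition~1.1]{CFI25}.
From now on $u$ is any solution.

For $k\ge0$, $i=i(k)$ and a Borel set $A\subset\Omega$ we define
\[
\calE_k(A):=\int_A|\eta_i|^2\dx+\sigma_{k+2}\int_{J_{u_i}\cap A}\dist([u_i],\Gamma_k)\,|A_i\nu_{u_i}|\dH^1,
\qquad \sfE_k:=\calE_k+\calE_{k+1}.
\]
These measures do not see openings in $\Gamma_k$. Clearly $\sfE_k(A)\le2F(u;A)$.

The object that we propagate through the scales is the following. Fix a nonzero function
$\phi_0\in C_c^\infty(B_{1/4};[0,1])$ and set $c_0:=\frac12\int\phi_0\dy$, so that $c_0<1/4$. Let $i=i(k)$ and $j=3-i$.
A disc $B^i_{t_k}(x)$ is a \emph{cell of generation $k$} if there is
$\phi\in C_c^\infty(B^i_{t_k/4}(x);[0,1])$ such that, in $i$-coordinates,
\begin{equation}\label{e:cell}
|\nabla\phi|\le\frac{T^3}{t_k},\qquad|\nabla^2\phi|\le\frac{T^6}{t_k^2},\qquad
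\Big|\int\eta_{i,i}\,\partial_j\phi\dy\Big|\ge c_0h_k .
\end{equation}
We also require that the disc be $\Omega$ if $k=0$, and be contained in $B^1_{1/2}(0)$ if $k\ge1$.

\subsection{A priori estimates}

\begin{lemma}\label{l:seed}
If $\delta$ is small, and $\eps_1$ is small depending on $\kappa$, then $F(u;\overline\Omega)\le2$ and $\Omega$ is a cell of
generation $0$.
\end{lemma}
\begin{proof}
We work in $1$-coordinates, where $\Omega=B_1$ and $\bar w_1=y_1y_2$. Let $\xi:=(y_2,y_1)$, so that
$\int_{B_1}|\xi|^2\dy=\pi/2$. For small $\eps_1$ we have $\|\nabla w_1-\xi\|_{L^2(B_1)}\le\delta^2$ and
$F(u;\overline\Omega)\le F(w;\overline\Omega)\le\pi/2+\delta^2\le2$. Since $\Psi(\nabla u)\ge(1-\delta^2)|\eta_1|^2$, it follows that
$\int_{B_1}|\eta_1|^2\dy\le\pi/2+C\delta^2$. The function $u_1-w_1$ vanishes outside $B_1$, $\Div\xi=0$, and
$\theta_1(z)\ge\sigma_2|z|$. Hence
\[
\Big|\int_{B_1}(\eta_1-\nabla w_1)\cdot\xi\dy\Big|\le|D^ju_1|(\overline{B_1})\le\frac2{\sigma_2}=\frac{2L^2}R\le\delta^2 .
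\]
Thus $\int_{B_1}\eta_1\cdot\xi\dy\ge\pi/2-C\delta^2$, and $\|\eta_1-\xi\|_{L^2(B_1)}\le C\delta$. Since
$\int\xi_1\partial_2\phi_0\dy=-2c_0$, the function $\phi_0$ satisfies \eqref{e:cell} if $\delta$ is small.
\end{proof}

The next lemma is a Caccioppoli inequality for one component. The constant in \eqref{e:g} is a power of $\kappa$,
so we cannot afford to multiply $u$ by a cutoff function. Instead, we keep the part of $u$ with values in the lattice and replace
the remainder by a harmonic function.

\begin{lemma}\label{l:cacc}
Let $k\ge1$, $i=i(k)$, $j=3-i$, $t_k\le\rho\le r_k$, and $B^i_{2\rho}(x)\subset\Omega$. Then
\[
\calE_k(B^i_\rho(x))\le C\delta^2\Big(\calE_k(B^i_{2\rho}(x))+\int_{B^i_{2\rho}(x)}|\eta_j|^2\dx\Big)+C\delta^{-2}\Lambda^2h_k^2 .
\]
\end{lemma}
\begin{proof}
We work in $i$-coordinates centred at $x$ and write $v:=u_i$, $\theta:=\theta_i$, $h:=h_k$, and $\calE:=\calE_k(B_{2\rho})$.
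Decompose $[v]=z+z'$, where $z$ is a nearest point of $\Gamma_k$, and set
\begin{equation}\label{e:X}
X:=\int_{B_{2\rho}}|\nabla v|\dy+\int_{J_v\cap B_{2\rho}}|z'|\dH^1\le C\rho\,\calE^{1/2}+\frac{s_k}h\,\calE .
\end{equation}

{\bf Step~1. Rounding.}
For $a\in(0,1)$ let $\hat v:=h\lfloor v/h+a\rfloor$. For almost every $a$, $\hat v\in SBV(B_{2\rho})$ and
$\nabla\hat v=0$. Let $e:=[\hat v]-z$, where $z=0$ outside $J_v$. At a point of $J_v$, the average of $|e|$ over $a$ is
$|z'|$. By the coarea formula, the average of $|D\hat v|(B_{2\rho}\setminus J_v)$ is $\int_{B_{2\rho}}|\nabla v|\dy$. We can therefore fix $a$ with
\begin{equation}\label{e:e}
\int_{B_{2\rho}}|e|\dH^1\le X .
\end{equation}
Then $\tilde v:=v-\hat v$ satisfies $|\tilde v|\le h$ and $|D\tilde v|(B_{2\rho})\le2X$. By slicing, there is a disc
$B:=B_{\rho'}$, with $\rho<\rho'<2\rho$, such that $|Dv|(\partial B)=|D\hat v|(\partial B)=0$ and the trace $\psi$ of $\tilde v$ on
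$\partial B$ has total variation $V\le4X/\rho$.

{\bf Step~2. Extension.}
We regard $\psi$ as a function of the angle. Let $\eps:=R^{-2/\gamma}$ and $\psi_\eps:=\psi*\varphi_\eps$, and let $H$ be
the harmonic extension of $\psi_\eps$ to $B$. The difference $\psi_\eps(\cdot+t)-\psi_\eps$ is bounded by $|t|V$ in $L^1$ and
by $Ch\min\{1,|t|/\eps\}$ in $L^\infty$. By Douglas' formula,
\begin{equation}\label{e:H}
\int_B|\nabla H|^2\dy\le C\int_{-\pi}^\pi\frac{\|\psi_\eps(\cdot+t)-\psi_\eps\|_{L^2}^2}{t^2}\dd t\le C\Lambda hV .
\end{equation}
Moreover $\|\psi_\eps-\psi\|_{L^1}\le\eps V$ and $\rho/s_k\le R^2$. Lemma~\ref{l:theta}(iii) and Jensen's inequality give
\begin{equation}\label{e:circle}
\int_{\partial B}\theta(\psi_\eps-\psi)\dH^1\le Ch^2R^2\Big(\frac{\eps V}h\Big)^\gamma\le C(h^2+hV).
\end{equation}

{\bf Step~3. Comparison.}
We replace $v$ by $\hat v+H$ in $B$ and leave $u_j$ unchanged. The new jumps are $z+e$ in $B$ and $\pm(\psi_\eps-\psi)$
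on $\partial B$. By Lemma~\ref{l:theta}(i)--(ii),
\[
\theta(z+e)\le\theta(z)+2\sigma_k|e|,\qquad\theta([v])\ge\theta(z)+\tfrac12\sigma_{k+2}|z'| .
\]
For the bulk term we use
\[
|\nabla v|^2-2\delta\nabla v\cdot\eta_j\ge\tfrac12|\nabla v|^2-2\delta^2|\eta_j|^2,\qquad
|\nabla H|^2-2\delta\nabla H\cdot\eta_j\le2|\nabla H|^2+\delta^2|\eta_j|^2 .
\]
The integrals of $\theta(z)$ are finite and cancel. Minimality, \eqref{e:e}--\eqref{e:circle} and $\sigma_k\le h/\rho$ now yield
\[
\tfrac12\calE_k(B)\le3\delta^2\int_B|\eta_j|^2\dy+Ch^2+C\Lambda\frac{hX}\rho .
\]
By \eqref{e:X} and $s_k/\rho\le L^2/R$, the last term is at most
\[
C\Lambda h\,\calE^{1/2}+C\frac{\Lambda L^2}R\,\calE\le\delta^2\calE+C\delta^{-2}\Lambda^2h^2 .\qedhere
\]
\end{proof}

\begin{proposition}\label{p:energy}
For a sufficiently small $\delta$, depending only on $\gamma$, and for all $k\ge1$ and $x\in B^1_{1/2}(0)$,
\begin{equation}\label{e:energy}
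\sfE_k\big(B^{i(k)}_{t_k}(x)\big)\le C\Lambda^2h_k^2 .
\end{equation}
\end{proposition}
\begin{proof}
Let $i=i(k)$, $j=3-i$, and $x\in B^1_{3/4}(0)$. Since $\kappa t_k\le1/R$, \eqref{e:incl} shows that all discs below lie in $\Omega$.
Choose a maximal family of points $x_l\in B^i_{t_k}(x)$ which are $r_{k+1}$-separated in $j$-coordinates. The discs
$B^j_{r_{k+1}}(x_l)$ cover $B^i_{t_k}(x)$. As $\kappa r_{k+1}=t_k$, the doubled discs lie in $B^i_{3t_k}(x)$. They have bounded
overlap, and by comparing areas there are at most $C\kappa^2$ of them. We apply Lemma~\ref{l:cacc} with index $k+1$ and
$\rho=r_{k+1}$ at each $x_l$, and with index $k$ and $\rho=t_k$ at $x$. Summing, and using $\kappa h_{k+1}\le h_k$, we obtain
\[
\sfE_k(B^i_{t_k}(x))\le C\delta^2\,\sfE_k(B^i_{3t_k}(x))+C\delta^{-2}\Lambda^2h_k^2 .
\]
Let $S(r)$ be the supremum of the left-hand side over $x\in B^1_r(0)$. The disc $B^i_{3t_k}(x)$ is covered by a bounded
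number of discs $B^i_{t_k}(x')$ centred in it. Hence we can fix $\delta$ so that
\[
S(r)\le\tfrac12S(r+3\kappa t_k)+C\delta^{-2}\Lambda^2h_k^2\qquad\text{for }r\le3/4 .
\]
We iterate this inequality $N:=\lfloor1/(12\kappa t_k)\rfloor$ times, starting from $r=1/2$, and use
$S(3/4)\le2F(u;\Omega)\le4$. Since $N\ge cRM^{k-1}$, we have $2^{-N}\le h_k^2$ for all $k\ge1$, and \eqref{e:energy} follows.
\end{proof}

From now on $\delta$ is fixed. By Lemma~\ref{l:seed}, estimate \eqref{e:energy} also holds for $k=0$ and $x=0$, hence
for every cell. We next bound averages of the stress.

\begin{lemma}\label{l:stress}
Let $k\ge1$, $i=i(k)$, $j=3-i$, $\tau:=\eta_i-\delta\eta_j$, and $\ell:=r_k/T^7$. In $i$-coordinates, there is a
probability measure $\vartheta$ on the segment $I:=[0,\ell]e_i$ such that
\[
\Big|\int\tau_j\,(f*\vartheta)\dy\Big|\le C\Lambda\frac{h_k}\ell\|f\|_{L^1}
\]
for every $f\in C_c^\infty(\R^2)$ with $(\supp f)_{4\ell}\subset\Omega$.
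\end{lemma}
\begin{proof}
Let $\zeta\in SBV(\R^2)$ have compact support in $\Omega$. Replacing $u_i$ by $u_i\pm\zeta$ and using the subadditivity of
$\theta_i$, we get
\begin{equation}\label{e:test}
2\Big|\int\tau\cdot\nabla\zeta\dy\Big|\le\int|\nabla\zeta|^2\dy+\int_{J_\zeta}\theta_i([\zeta])\dH^1 .
\end{equation}
Taking small multiples of smooth functions shows that $\Div\tau=0$.

Write $h:=h_k$, $s:=s_k$, and let $P:=\{0,\ell e_i\}$. Note that $s\ll\ell\le R^2s$. Let $\chi$ be a cutoff function which
vanishes in $(P)_s$ and outside $B_{3\ell}$ and equals $1$ in $B_{2\ell}\setminus(P)_{2s}$, with
$\int|\nabla\chi|^2\dy\le C$. In complex notation, set
\[
\zeta(y):=\frac h{2\pi}\,\chi(y)\arg\frac{y-\ell e_i}y ,
\]
with the principal branch of the argument. Then $D^j\zeta=\pm h\chi\,e_j\calH^1\res I$, and
$\int|\nabla\zeta|^2\dy\le Ch^2\log(\ell/s)\le C\Lambda h^2$. The jump equals $\pm h$ except on a set of length at most $4s$. By
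Lemma~\ref{l:theta}(i) and (iii), it costs at most $2\sigma_kh\ell+Ch^2\le Ch^2$.

We apply \eqref{e:test} to the translates of $\zeta$ and integrate against $f$. This gives
$|\int\tau\cdot(f*\nabla\zeta)\dy|\le C\Lambda h^2\|f\|_{L^1}$. Now $f*\nabla\zeta=\nabla(f*\zeta)-f*D^j\zeta$, and the first term does not
contribute because $\Div\tau=0$. It suffices to let $\vartheta$ be the normalization of $\chi\calH^1\res I$, whose mass is at
least $\ell/2$.
\end{proof}

\subsection{Quantization of dislocations}
The dislocation density of $u_i$ is the distribution
\[
\mu_i(\phi):=\int\nabla u_i\wedge\nabla\phi\dx .
\]
It has the same expression in $1$-coordinates and in $2$-coordinates. We show that, well above the scale $s_k$, the
distribution $\mu_{i(k)}/h_k$ is close to a function with integer local integrals.

Let $k\ge1$ and work in $i(k)$-coordinates. Write $v:=u_{i(k)}$, $h:=h_k$, $s:=s_k$, and $\sfm:=h^{-2}\calE_k$. Fix a
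radial function $\chi_0\in C_c^\infty(B_{1/2})$ with integral $1$, and define
\[
U:=e^{2\pi\mathrm iv/h},\qquad W:=U*\varphi_s,\qquad Y:=\{|W|\le\tfrac12\},\qquad\omega:=\chi_0(W)\det\nabla W .
\]
Note that $\omega=0$ outside $Y$.

\begin{lemma}\label{l:jac}
Let $S$ be a compact set with $(S)_{4s}\subset\Omega$. Then:
\begin{itemize}
\item[(i)] $\sfm(B_s(y))\ge c$ for every $y\in Y\cap S$;
\item[(ii)] $\int_S|\omega|\dy\le C\sfm((S)_{4s})$, and $\int_Z\omega\dy\in\Z$ for every rectangle $Z\subset S$ with
$\partial Z\cap Y=\emptyset$;
\item[(iii)] for every Lipschitz function $\phi$ supported in $S$,
\[
\Big|\frac{\mu_{i(k)}(\phi)}h-\int\omega\phi\dy\Big|\le Cs\,\Lip(\phi)\,\sfm((S)_{4s}).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Since $|[U]|\le2\pi\dist([v],\Gamma_k)/h$ and $\sigma_{k+2}=h/s$, we have
\begin{equation}\label{e:Um}
|\nabla U|^2\calL^2+s^{-1}|D^jU|\le C\sfm .
\end{equation}
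Let $B$ be a disc of radius $s$ or $2s$, and let $U_B$ be the mean of $U$ on $B$. By \eqref{e:Um},
$|DU|(B)\le Cs(\sfm(B)^{1/2}+\sfm(B))$. The planar Sobolev--Poincar\'e inequality and $|U|=1$ then give
\[
\int_B|U-U_B|^2\dy\le C\min\{s^2,|DU|(B)^2\}\le Cs^2\sfm(B).
\]
Consequently $1-|W(y)|+s|\nabla W(y)|\le C\sfm(B_s(y))^{1/2}$, which proves (i). Also
$\int_{B_s(y)}|U-W|^2\le Cs^2\sfm(B_{2s}(y))$, and a covering argument yields
\begin{equation}\label{e:UW}
\int_S\big(|\nabla W|^2+s^{-2}|U-W|^2\big)\dy\le C\sfm((S)_{4s}).
\end{equation}
This proves the estimate in (ii). The integral $\int_Z\omega\dy$ is the degree of $W/|W|$ on $\partial Z$.

For (iii) we may assume by approximation that $\phi$ is smooth. Let $\beta(r):=r^{-2}\int_{B_r}\chi_0$. This function is Lipschitz
on $[0,1]$ with $\beta(1)=1$, and $\chi_0\dd w_1\wedge\mathrm dw_2$ is the differential of the form
$\frac1{2\pi}\beta(|w|)(w_1\mathrm dw_2-w_2\mathrm dw_1)$. Write $J(W):=W_1\nabla W_2-W_2\nabla W_1$, and similarly for $U$. Then
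\[
\int\omega\phi\dy=\frac1{2\pi}\int\beta(|W|)J(W)\wedge\nabla\phi\dy,\qquad
\frac{\mu_{i(k)}(\phi)}h=\frac1{2\pi}\int J(U)\wedge\nabla\phi\dy .
\]
We have $|\beta(|W|)-1|\le C|U-W|$ and, for $l=1,2$,
\[
J(U)_l-J(W)_l=(U-W)\wedge(\partial_lU+\partial_lW)+\partial_l(W\wedge U),
\]
where $\partial_l$ denotes the approximate derivative. The distributional gradient of $W\wedge U$ is curl-free, so that
$|\int\nabla(W\wedge U)\wedge\nabla\phi\dy|\le\Lip(\phi)|D^jU|(S)$. The left-hand side of (iii) is thus at most
\[
C\Lip(\phi)\Big(\int_S|U-W|(|\nabla U|+|\nabla W|)\dy+|D^jU|(S)\Big),
\]
and we conclude by \eqref{e:Um} and \eqref{e:UW}.
\end{proof}

\subsection{Multiplication of dislocations}\label{ss:mult}

\begin{proposition}\label{p:mult}
Let $B^{i(k)}_{t_k}(x)$ be a cell of generation $k\ge0$. Then $B^{i(k)}_{t_k/2}(x)$ contains $\kappa^2$ cells of generation
$k+1$ with pairwise disjoint closures. Each of these cells $B'$ satisfies
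\begin{equation}\label{e:length}
\calH^1(J_u\cap B')\ge\frac{t_{k+1}}{2T^2\kappa^{1/2}} .
\end{equation}
\end{proposition}
\begin{proof}
We treat the case $i(k)=1$. The other one follows by exchanging the indices $1$ and $2$, both in the domain and in the target.
Let $B:=B^1_{t_k}(x)$, let $\phi$ be as in \eqref{e:cell}, and write $h:=h_{k+1}$, $t:=t_{k+1}$, $s:=s_{k+1}$. By
\eqref{e:energy},
\begin{equation}\label{e:parent}
\sfE_k(B)\le C\Lambda^2h_k^2=C\Lambda^2\kappa^2L^2h^2 .
\end{equation}

{\bf Step~1. The second component has a large dislocation density.}
In this step we use $1$-coordinates. There the gradient of $u_2$ is $(\kappa\eta_{2,1},\kappa^{-1}\eta_{2,2})$. With
$\tau:=\eta_2-\delta\eta_1$ and $f:=\partial_2\phi$ we therefore have
\begin{equation}\label{e:lever}
\frac{\mu_2(\phi)}\kappa=\delta\int\eta_{1,1}f\dy+\int\tau_1f\dy-\frac1{\kappa^2}\int\eta_{2,2}\,\partial_1\phi\dy .
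\end{equation}
By \eqref{e:cell}, the first term has modulus at least $\delta c_0h_k$. By \eqref{e:cell} and \eqref{e:parent}, the last one is bounded by
$C\kappa^{-2}\Lambda T^3h_k$. For the second one we use Lemma~\ref{l:stress} with index $k+1$, so that
$\ell=r_{k+1}/T^7=t_k/(\kappa T^7)$. In $1$-coordinates the measure $\vartheta$ is carried by a segment of length
$\kappa\ell=t_k/T^7$ issuing from the origin. Hence \eqref{e:cell} gives $\|f-f*\vartheta\|_{L^2}\le C/T$ and $\|f\|_{L^1}\le CT^3t_k$, and
\[
\Big|\int\tau_1f\dy\Big|\le\frac CT\|\tau\|_{L^2(B)}+C\Lambda\frac h\ell\,T^3t_k
\le\frac{C\Lambda h_k}T+\frac{C\Lambda T^{10}h_k}L\le\frac{Ch_k}{\Lambda^4}.
\]
Inserting these estimates in \eqref{e:lever}, we obtain
\begin{equation}\label{e:signal}
|\mu_2(\phi)|\ge\tfrac12\delta c_0\kappa h_k=c\,\kappa^2L\,h .
\end{equation}

{\bf Step~2. Grouping the cores in rectangles.}
From now on we use $2$-coordinates, and $\sfm$, $Y$, $\omega$ refer to the index $k+1$. By \eqref{e:cell} and \eqref{e:incl},
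\begin{equation}\label{e:Lipphi}
t\Lip(\phi)\le\frac{\kappa tT^3}{t_k}=\frac{T^3}R .
\end{equation}
Let $S$ be the closure of $(\supp\phi)_t$. Since $\kappa t=t_k/R$, we have $(S)_{10t}\subset B^1_{t_k/2}(x)\subset B^1_{1/2}(0)$. Hence
Proposition~\ref{p:energy}, with index $k+1$, gives
\begin{equation}\label{e:child}
\sfm(B_{5t}(y))\le C\Lambda^2\qquad\text{for all }y\in S .
\end{equation}
Let $P$ be a maximal $2s$-separated subset of $Y\cap S$. By Lemma~\ref{l:jac}(i) and \eqref{e:child}, there is
$N_0\le C\Lambda^2$ such that each disc $B_{4t}(y)$, $y\in S$, contains at most $N_0$ points of $P$.

Set $a:=t/T$ and $b:=t/T^2$, so that $2s\le b$. We start from the rectangles $y+[-2b,2b]\times[-2a,2a]$, $y\in P$. As long as two
rectangles of the family intersect, we replace them by the smallest rectangle containing both. A rectangle which originates from $l$
points of $P$ has width at most $4lb$ and height at most $4la$. Throughout the process $l\le N_0$. Indeed, merging two rectangles with
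this property gives one of diameter at most $16N_0a<t/8$, which contains at most $N_0$ points of $P$. We end with finitely many disjoint
rectangles of diameter less than $t/8$. Let $\mathcal Z$ be the family of those which meet $\supp\phi$; they are contained in $S$.

For $Z\in\mathcal Z$ and $0\le\varsigma\le1$, let $Z^\varsigma$ be obtained by moving the vertical sides of $Z$ inwards by $\varsigma b$ and the
horizontal sides by $\varsigma a$. Every point of $Y\cap S$ is within distance $2s$ of $P$. Therefore
\begin{equation}\label{e:collar}
Y\cap\supp\phi\subset\bigcup_{Z\in\mathcal Z}Z,\qquad Y\cap Z\subset Z^1\quad\text{for all }Z\in\mathcal Z .
\end{equation}
By Lemma~\ref{l:jac}(ii) and \eqref{e:child}, $d_Z:=\int_Z\omega\dy$ is an integer with $|d_Z|\le C\Lambda^2$.

{\bf Step~3. Many rectangles have nonzero degree.}
Let $y_Z$ be the centre of $Z$. We apply Lemma~\ref{l:jac}(iii), and then replace $\phi$ by $\phi(y_Z)$ on each $Z$. Using
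\eqref{e:collar}, Lemma~\ref{l:jac}(ii), \eqref{e:Lipphi} and \eqref{e:parent}, we find
\[
\Big|\frac{\mu_2(\phi)}h-\sum_{Z\in\mathcal Z}d_Z\,\phi(y_Z)\Big|\le C(s+t)\Lip(\phi)\,\sfm(B)
\le C\frac{T^3\Lambda^2L^2}R\,\kappa^2\le\kappa^2 .
\]
In view of \eqref{e:signal}, at least $c\kappa^2L/\Lambda^2$ rectangles have $d_Z\ne0$. Each rectangle contains a point of $P$, so
a disc $B_{3t}(y_Z)$ contains at most $N_0$ centres. Since $cL/\Lambda^4\ge1$, we can select $\kappa^2$ rectangles with $d_Z\ne0$
whose centres are at mutual distance at least $3t$. The discs $B_t(y_Z)$ then have disjoint closures and lie in $B^1_{t_k/2}(x)$.

{\bf Step~4. The new discs are cells.}
Fix one of the selected rectangles $Z$. Let $\psi$ be any Lipschitz function supported in $Z$, with $\psi=1$ on $Z^1$ and
$\Lip(\psi)\le C/b$. By \eqref{e:collar}, $\int\omega\psi\dy=d_Z$. Hence Lemma~\ref{l:jac}(iii) and \eqref{e:child} give
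\begin{equation}\label{e:vortex}
|\mu_2(\psi)|\ge h\Big(1-C\frac sb\Lambda^2\Big)\ge\frac h2 .
\end{equation}
We choose $\psi$ as a product of two smooth cutoff functions, with transition layers of width $b$ in $y_1$ and $a$ in $y_2$. Then
$\supp\psi\subset B_{t/4}(y_Z)$, $|\nabla\psi|\le C/b\le T^3/t$, and $|\nabla^2\psi|\le C/b^2\le T^6/t^2$. Moreover $|\partial_2\psi|\le C/a$, and
$\partial_2\psi$ is supported in a set of area at most $CN_0ab$. Together with \eqref{e:child} this gives
\[
\Big|\int\eta_{2,1}\,\partial_2\psi\dy\Big|\le C\Lambda h\Big(\frac{N_0b}a\Big)^{1/2}\le\frac{C\Lambda^2h}{T^{1/2}}\le\frac h4 .
\]
Since $\mu_2(\psi)=\int(\eta_{2,1}\partial_2\psi-\eta_{2,2}\partial_1\psi)\dy$, we deduce from \eqref{e:vortex} that
$|\int\eta_{2,2}\,\partial_1\psi\dy|\ge h/4\ge c_0h$. Thus $B_t(y_Z)$ is a cell of generation $k+1$.

{\bf Step~5. Length of the crack.}
Define $\varpi:Z\to[0,1]$ by $\varpi:=\varsigma$ on $\partial Z^\varsigma$ and $\varpi:=1$ on $Z^1$. This function is $1/b$-Lipschitz. Assume that
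$\calH^1(J_{u_2}\cap Z)<b/2$. Then $G:=[0,1]\setminus\varpi(J_{u_2}\cap Z)$ has measure larger than $1/2$, and \eqref{e:vortex} applies to
\[
\psi:=\frac{\calL^1(G\cap[0,\varpi])}{\calL^1(G)},
\]
extended by zero outside $Z$. By slicing in bi-Lipschitz polar coordinates, for almost every $\varsigma\in G$ the restriction of $u_2$ to the
closed curve $\partial Z^\varsigma$ is absolutely continuous, and its derivative is the tangential component of $\nabla u_2$. The circulation of
$\nabla u_2$ along such a curve is zero. By the coarea formula $\mu_2(\psi)$ is, up to the sign, the average of these circulations over
$G$. Hence $\mu_2(\psi)=0$, contradicting \eqref{e:vortex}. So $\calH^1(J_{u_2}\cap Z)\ge b/2$. Returning to the original coordinates
reduces lengths at most by the factor $\kappa^{-1/2}$, and \eqref{e:length} follows.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{t:fractal}]
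As $\kappa\to\infty$,
\[
d':=\frac{2\log\kappa}{\log M}\to\frac2{2-\gamma}=1+\frac\gamma{2-\gamma},\qquad
\kappa^2\lambda^pM^{p-2}=\frac1{L^2}\Big(\frac RL\Big)^{p-2}\to\infty .
\]
We fix $\kappa$ so large that the results above hold, that $d'\ge d$, and that the second quantity exceeds $1$. We then choose $\eps_1$ as in
Lemma~\ref{l:seed}. The properties of $\Psi$ and $g$, and the existence of a minimizer, were established in Section~\ref{ss:model}.

Let $u$ be any minimizer. By Lemma~\ref{l:seed} and Proposition~\ref{p:mult}, there are families $\mathcal C_k$ of $\kappa^{2k}$ cells of
generation $k$ with disjoint closures, such that each cell of $\mathcal C_k$ compactly contains $\kappa^2$ cells of $\mathcal C_{k+1}$. The set
\[
\Sigma:=\bigcap_{k\ge1}\ \bigcup_{B\in\mathcal C_k}\overline B
\]
is a compact subset of $\Omega$. It is contained in $\overline{J_u}$, because these cells meet $J_u$ by \eqref{e:length} and their diameters
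tend to zero.

Consider the probability measure on $\Sigma$ which gives mass $\kappa^{-2k}=t_k^{d'}$ to each cell of $\mathcal C_k$. If
$t_{k+1}<\kappa^{1/2}\rho\le t_k$, then $B_\rho(x)\subset B^{i(k)}_{t_k}(x)$, so $B_\rho(x)$ meets at most nine cells of $\mathcal C_k$. Its mass is
therefore at most $9t_k^{d'}\le C_\kappa\rho^{d'}$. The mass distribution principle gives $\dim_\calH\Sigma\ge d'$, which proves (i).

An open set $U\supset\Sigma$ contains all cells of $\mathcal C_k$ for large $k$. By \eqref{e:length},
$\calH^1(J_u\cap U)\ge c_\kappa(\kappa^2/M)^k$, and $\kappa^2>M$ because $d'>1$. This proves (ii). Finally, \eqref{e:cell} and H\"older's
inequality give $\int_B|\nabla u|^p\dx\ge c_{\kappa,p}\,h_k^pt_k^{2-p}$ for each $B\in\mathcal C_k$. Hence
$\int_U|\nabla u|^p\dx\ge c_{\kappa,p}(\kappa^2\lambda^pM^{p-2})^k$ for all large $k$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sharp}]
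The upper bound is Theorem~\ref{t:upper} with $q=2$, and for $n=2$ the lower bound is Theorem~\ref{t:fractal}. For $n\ge3$ we split vectors
as $x=(x',x'')\in\R^2\times\R^{n-2}$, and likewise the columns of $\xi\in\R^{2\times n}$. We set
\[
\Psi_n(\xi):=\Psi(\xi')+|\xi''|^2,\qquad g_n(z,\nu):=\sum_{i=1}^2\theta_i(z_i)\,|(A_i\nu',\nu'')| .
\]
The proof of Lemma~\ref{l:theta} shows that $g_n$ satisfies \eqref{e:g}--\eqref{e:gell}. By slicing, the energy of any $SBV$ function in a
cylinder is at least the integral over $x''$ of the planar energies of its sections, with equality for functions independent of $x''$. Thus, if
$u$ solves \eqref{e:Dirichlet}, then $x\mapsto u(x')$ is a local minimizer in $\Omega\times(0,1)^{n-2}$. The closure of its jump set contains
$\Sigma\times(0,1)^{n-2}$, which has dimension at least $n-2+d$. Letting $d\uparrow1+\frac\gamma{2-\gamma}$ concludes the proof.
\end{proof}

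\end{document}
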